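\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref}

\newcommand{\bG}{\mathbf{G}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\h}{ht}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}

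\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{cor*}{Corollary}
\newtheorem*{conj*}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Simultaneous equidistribution]{Simultaneous equidistribution of toric periods with an almost polynomial rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Embed a quadratic torus diagonally in a product of pairwise non-isomorphic inner forms of $\PGL_2$ over a number field. Michel and Venkatesh conjectured that its adelic orbits equidistribute as the discriminant $D$ grows. Methods based on $L$-functions save a power of $\log D$. We obtain the rate $\exp(-c\log D/\log\log D)$, for any number of factors and for all orders, signatures and levels. The only hypothesis is a supply of small split primes, which is known over $\Q$. If the conductor has a divisor of suitable size, we save a power of $D$. The proof combines an entropy argument with expansion in products of groups $\SL_2(\mathbb{F}_p)$.
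\end{abstract}

\maketitle

\section{Introduction}

Integer points on a sphere, Heegner points, closed geodesics and supersingular reductions of CM elliptic curves all come from one construction, an adelic orbit of a quadratic torus in an inner form of $\PGL_2$. Linnik \cite{Li} showed that such sets equidistribute as their discriminant $D$ grows, provided that a fixed prime splits in the quadratic field. Duke \cite{Du} removed this condition and saved a power of $D$ in the error term.

\subsection{Simultaneous equidistribution}

Michel and Venkatesh \cite{MV} asked what happens when one torus is placed in two different inner forms at once. The joinings theorem of Einsiedler and Lindenstrauss \cite{EL} answers this when two fixed primes split, but gives no rate; see \cite{AES,ALMW,Kh} for applications.

The first rate is due to Blomer and Brumley \cite{BB}. They work over $\Q$, with two factors, maximal orders and test functions in the discrete spectrum. Assuming the Generalized Riemann Hypothesis for automorphic $L$-functions of degree up to $8$, they obtain the error term $(\log D)^{-1/4+\varepsilon}$. For imaginary quadratic fields, Blomer, Brumley and Radziwi\l\l\ \cite{BBR} reduced the hypothesis to a small zero-free region for the quadratic character and included the continuous spectrum. Their saving is at most a power of $\log D$. For the related mixing conjecture, see \cite{Kh,BBK} and the recent qualitative solution for CM points by Kim \cite{Ki}.

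In this paper we replace the logarithmic rate by an almost polynomial one. Here is a special case.

\medskip
\noindent{\sc Example.} Fix distinct primes $p_1,\dots,p_r$ and supersingular elliptic curves $e_j$ over $\overline{\mathbb{F}}_{p_j}$. Let $w_j$ be the mass of $e_j$ when the supersingular curves are weighted in inverse proportion to their number of automorphisms. Let $E$ be an imaginary quadratic field of discriminant $-D$ in which all $p_j$ are inert. \emph{Among the elliptic curves with complex multiplication by $\mathcal{O}_E$, the proportion which reduce to $e_j$ at a given place above $p_j$, for every $j$, is}
\[
w_1\cdots w_r+O\Big(\exp\Big(-c\frac{\log D}{\log\log D}\Big)\Big).
\]
The translation into adelic language can be found in \cite{ALMW}.

\subsection{The conjecture of Michel--Venkatesh}

Let $F$ be a number field with ring of integers $\fo$ and adele ring $\A$. Let $\bB_1,\dots,\bB_r$ be pairwise non-isomorphic quaternion algebras over $F$. Put $\bG_j=\mathbf{PB}_j^\times$ and $\bG=\prod_j\bG_j$, and give $[\bG]=\bG(F)\backslash\bG(\A)$ its invariant probability measure $\vol$. Let $\bG(\A)^+$ be the image of the adelic points of the simply connected cover.

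Let $E=F(v)$, with $v^2\in F$, be a quadratic field extension with embeddings $\iota_j:E\to\bB_j(F)$. They define a diagonal embedding $\iota$ of $\bT=(\mathrm{Res}_{E/F}\mathbb{G}_m)/\mathbb{G}_m$ in $\bG$. For any ${\rm g}=({\rm g}_j)\in\bG(\A)$, the \emph{diagonal homogeneous toral subset}
\[
Y=\bG(F)\,\iota(\bT(\A))\,{\rm g}\subset[\bG]
\]
carries a unique probability measure $\mu$ invariant under $H={\rm g}^{-1}\iota(\bT(\A)){\rm g}$.

Fix maximal orders $\mathscr{O}_j$, taking $M_2(\fo)$ if $\bB_j$ is split, and normalize absolute values so that the product formula holds. On $\bB_j(F_w)$ let $\|\cdot\|_w$ be the norm defined by the lattice $\mathscr{O}_{j,w}$ if $w$ is finite, and a Euclidean norm (squared if $w$ is complex) otherwise. Write $\|b\|=\prod_w\|b_w\|_w$ and
\[
\bv_j={\rm g}_j^{-1}\iota_j(v){\rm g}_j,\qquad D_j=\|\bv_j\|^2,\qquad D=\min_jD_j.
\]
Up to a bounded factor, $D_j$ is the discriminant of the $j$-th projection of $Y$ in the sense of \cite[\S4.2]{ELMV}. The following was proposed for $r=2$; see \cite{MV} and \cite[\S1.2]{BB}.

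\begin{conj*}[Michel--Venkatesh]
As $D\to\infty$, every weak-$*$ limit of the measures $\mu$ is a homogeneous probability measure invariant under $\bG(\A)^+$.
\end{conj*}

\subsection{Main results}

For a positive integer $M$ let $K(M)\subset\bG(\A_f)$ be the image of the group of units of $\prod_j\widehat{\mathscr{O}}_j$ congruent to $1$ modulo $M$. A Borel function or subset of $[\bG]$ has \emph{level} $M$ if it is right $K(M)$-invariant. For such a function $f$, let $\Pi f(x)$ be the mean of $f$ over the open set $x\bG(\A)^+K(M)$; this does not depend on the choice of $M$. Fix a norm on the Lie algebra of $\bG(F_\infty)$ and put
\[
\Lip(f)=\sup_{x,\;Z\ne0}|f(x\exp Z)-f(x)|/|Z|.
\]
We use one hypothesis, which depends on a constant $A\ge1$.

\medskip
\noindent$(\mathrm{H}_A)$\quad\emph{For every $R\ge(\log D)^A$, at least $R^{2/3}$ primes of $F$ with norm in $[R,2R]$ split in $E$.}
\medskip

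\begin{theorem}\label{thm1}
There are $c,\delta>0$ with the following property. If $D\ge16$ and $(\mathrm{H}_A)$ holds, then every function $f$ of level $M\le D^\delta$ satisfies
\[
|\mu(f)-\mu(\Pi f)|\ll\|f\|_\infty\exp\Big(-c\frac{\log D}{\log\log D}\Big)+\Lip(f)D^{-\delta}.
\]
All constants depend only on $F$, the algebras $\bB_j$, and $A$.
\end{theorem}

The measure $f\mapsto\mu(\Pi f)$ is the invariant measure on the preimage of a coset of a closed subgroup of the compact abelian group $[\bG]/\bG(\A)^+$. Limits of such measures have the same form. Hence Theorem \ref{thm1} implies the conjecture under $(\mathrm{H}_A)$.

Let $\eta_E$ be the quadratic character of $E/F$. Its conductor has norm $O(D)$, see Section \ref{sec:primes}. If $L(s,\eta_E)\ne0$ for $\operatorname{Re}s>\vartheta$, where $1/2\le\vartheta<1$, the explicit formula \cite[Ch.~5]{IK} gives
\[
\sum_{\Nm p\le R}\eta_E(p)\log\Nm p\ll R^\vartheta(\log RD)^2.
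\]
Together with the prime ideal theorem in $F$, this yields $(\mathrm{H}_A)$ for any $A>2/(1-\vartheta)$ and all large $D$. By the recent preprint \cite{OAI}, no Dirichlet $L$-function vanishes in $\operatorname{Re}s>7/8$. We use that result only to deduce the following, from which the example above follows.

\begin{cor*}
For $F=\Q$, Theorem \ref{thm1} holds without the hypothesis $(\mathrm{H}_A)$.
\end{cor*}

Zero-free half-planes over other number fields are studied in \cite{Liu}. Any such half-plane for the quadratic characters of $F$ removes the hypothesis over $F$ in the same way. For fixed $E$ and large $D$ the hypothesis always holds.

For non-maximal orders we can often save a power. Write $\mathcal{O}_\fc=\fo+\fc\mathcal{O}_E$.

\begin{theorem}\label{thm2}
Assume $(\mathrm{H}_A)$, and suppose that $D_j\le D^2$ and $\iota_j(E)\cap{\rm g}_j\widehat{\mathscr{O}}_j{\rm g}_j^{-1}=\iota_j(\mathcal{O}_\fc)$ for all $j$. There is $\delta>0$, depending only on $F$, the $\bB_j$ and $A$, such that for every $\fb\mid\fc$ with $\Nm\fb\le D^\delta$ and every $f$ of level $M\le\Nm\fb^\delta$ we have
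\[
|\mu(f)-\mu(\Pi f)|\ll\big(\|f\|_\infty+\Lip(f)\big)\Nm\fb^{-\delta}.
\]
\end{theorem}

One expects a power saving for maximal orders too. We do not prove this; Remark \ref{rem:limit} explains where the method stops. Our constants $c$ and $\delta$ are very small.

\subsection{Beyond fractional moments}

The methods of \cite{BB,BBR} expand the period in characters of $[\bT]$ and then take absolute values. The resulting fractional moment of $L$-functions is expected to have logarithmic size \cite[\S5]{BB}, so a better rate needs another approach. We use neither period formulae nor Duke's theorem. Instead we prove that $\mu$ cannot give much mass to a small set of level at most $D^\delta$ (Theorem \ref{thm3}). We apply this to the set on which an average of $H$-translates of $f$ is large.

Several ideas are borrowed. Averaging over the torus and transferring a large deviation bound goes back to Linnik; see also \cite{Ven}. Closest to our Section \ref{sec:average} is \cite{Ki}, which averages over $2^k$ translates at split primes supplied by \cite{OAI}, and makes the transfer by counting embeddings of lattices. Letting one place generate entropy at another is in the spirit of \cite{Ho,BLMV}, and our use of many primes is related to \cite{BL,Ta}. Section \ref{sec:expansion} rests on the Bourgain--Gamburd method \cite{BG}, in the form due to Varj\'u \cite{Var}, and on escape from subvarieties as in \cite{EMO}.

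\subsection{The plan of the paper}

Section \ref{sec:prelim} collects preliminaries and Section \ref{sec:examples} gives examples. Section \ref{sec:reduction} reduces Theorems \ref{thm1} and \ref{thm2} to Theorem \ref{thm3}. After an informal outline in Section \ref{sec:heuristics}, we supply the Diophantine input in Section \ref{sec:escape} and the group-theoretic input in Section \ref{sec:expansion}. Theorem \ref{thm3} is proved in Section \ref{sec:proof}.

\section{Heights, primes and Hecke operators}\label{sec:prelim}

From now on $D$ is large. The letter $C$ denotes a constant, depending only on $F$ and the $\bB_j$, which may change from line to line. Implied constants and the threshold for $D$ may also depend on $A$ and on fixed parameters such as the integer $m$ below. We write $(af)(x)=f(xa)$.

\subsection{Heights}

For $x\in\bG(\A)$ put $\h(x)=\max_j\prod_w\|x_{j,w}\|_w|\nr x_{j,w}|_w^{-1/2}$, where $\nr$ is the reduced norm. Then
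\[
\h(xy)\ll\h(x)\h(y),\qquad\h(x^{-1})\asymp\h(x),\qquad\|x_jbx_j^{-1}\|\ll\h(x)^2\|b\|.
\]
On $\bB_j(F)\setminus\{0\}$ the function $\|b\|$ is a projective height. Hence $\|b\|\gg1$, and $\bG(F)$ has $O(R^C)$ elements of height at most $R$. If $x$ lies above a point of $Y$, then $x_j\bv_jx_j^{-1}$ is a $\bG_j(F)$-conjugate of $\iota_j(v)$. In particular it is rational and generates a field.

At most one algebra is split. If $\bB_j=M_2$ and $\xi\in F^2$ is a non-zero row vector, put
\[
|\xi|_x=\prod_w\|\xi x_{j,w}\|_w|\det x_{j,w}|_w^{-1/2},\qquad\alpha(x)=\min_\xi|\xi|_x,
\]
with the standard local norms. The number $|\xi|_x$ depends only on the line $F\xi$, and $|\xi|_{\gamma x}=|\xi\gamma_j|_x$ for $\gamma\in\bG(F)$. Distinct lines satisfy $|\xi|_x|\xi'|_x\ge1$ by the product formula. If no algebra is split, put $\alpha=1$. In either case $\alpha$ is a bounded function of level $1$ on $[\bG]$.

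Let $S$ be a large finite set of places, containing the infinite ones, those above $2$, and those ramified in some $\bB_j$. For $p\notin S$ we identify $\mathscr{O}_{j,p}$ with $M_2(\fo_p)$ and put $K_p=\PGL_2(\fo_p)^r$. By reduction theory \cite{Bo} there is a strict Borel fundamental domain for $[\bG]$ of the form $\mathcal{F}_S\times\prod_{p\notin S}K_p$ in which the lift $\tilde x$ of $x\in[\bG]$ satisfies
\begin{equation}\label{lift}
\h(\tilde x)\ll\alpha(x)^{-1}.
\end{equation}

For small $\epsilon$ let $U_\epsilon=\{\exp Z:|Z|\le\epsilon\}\subset\bG(F_\infty)$. If $u$ is Haar-random in $U=U_\epsilon K(M)$, then for any $x\in[\bG]$
\begin{equation}\label{density}
\text{the law of $xu$ has density}\ \ll\Big(\frac{M}{\epsilon\,\alpha(z)}\Big)^C\ \text{at $z\in[\bG]$}.
\end{equation}
Indeed, $U$ has Haar measure $\gg(\epsilon/M)^C$, and two preimages of $z$ differ by an element of $\bG(F)\cap\tilde zU^{-1}U\tilde z^{-1}$, which has height $\ll\alpha(z)^{-2}$.

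\subsection{Good primes}\label{sec:primes}

We have $D_j=\prod_wD_{j,w}$ with $D_{j,w}=\|\bv_{j,w}\|_w^2/|v^2|_w\gg1$. For $p\notin S$ this factor is a non-negative integral power of $\Nm p$, and it exceeds $1$ if $p$ ramifies in $E$. This gives the bound for the conductor of $\eta_E$ used above.

Call $p\notin S$ \emph{good} if $\Nm p$ is a prime number, $p$ splits in $E$, and $D_{j,p}=1$ for all $j$. Only $O(R^{1/2})$ primes of norm at most $2R$ fail the first condition, and $O(\log D_1\cdots D_r)$ fail the last. So $(\mathrm{H}_A)$ has the following consequence.
\begin{equation}\label{supply}
\parbox{0.85\textwidth}{If $R\ge(\log D)^A$ and $R\ge(\log MD_1\cdots D_r)^2$, there are at least $R^{1/2}$ good primes whose norms are distinct, lie in $[R,2R]$, and do not divide $M$.}
\end{equation}

Multiplying ${\rm g}$ on the right by an element of $\prod_{p\notin S}K_p$ affects none of our statements. We may therefore assume that at each good prime the $\bv_{j,p}$ are all the same multiple of $\diag(1,-1)$. Then $H$ contains the element $a_p\in\bG(F_p)$ with all $r$ components equal to $\diag(\varpi_p,1)$, where $\varpi_p$ is a uniformizer. If $f$ has level $M$, then $a_pf$ has level $M\,\Nm p$.

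Suppose that $\bB_j=M_2$. Call a good prime $p$ \emph{special} for $(\xi,x)$ if a primitive multiple of $\xi x_{j,p}$ has a coordinate divisible by $p$. Replacing $x$ by $xa_p^{\pm1}$ multiplies $|\xi|_x$ by $\Nm p^{1/2}$ or $\Nm p^{-1/2}$. If $p$ is not special, the factor is $\Nm p^{1/2}$ for both signs.

\begin{lemma}\label{lem:special}
If $x$ lies above a point of $Y$, the product of the norms of the special primes for $(\xi,x)$ is $\ll|\xi|_x^2D_j^{1/2}$. In particular $\alpha\gg D_j^{-1/4}$ on $Y$.
\end{lemma}

\begin{proof}
The rational matrix $x_j\bv_jx_j^{-1}$ has no rational eigenvector. Hence
\[
\det(\xi,\xi x_j\bv_jx_j^{-1})=\det(\xi x_j,\xi x_j\bv_j)/\det x_j
\]
lies in $F^\times$. Its absolute value at $w$ is at most $\|\xi x_{j,w}\|_w^2\|\bv_{j,w}\|_w/|\det x_{j,w}|_w$, up to a constant at the infinite places. At a special prime we gain a factor $\Nm p^{-1}$. Now apply the product formula.
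\end{proof}

\subsection{Hecke operators}

The reduced norm identifies $[\bG]/\bG(\A)^+$ with $(\A^\times/F^\times\A^{\times2})^r$, and it maps each factor of $K(M)$ onto the image of the units congruent to $1$ modulo $M$. We call the sets $x\bG(\A)^+K(M)$ the \emph{components} of level $M$. They have equal volume, and their number is $\varkappa(M)\ll_\varepsilon M^\varepsilon$. Put
\[
\|\phi\|_*=\sup_x\big(\Pi|\phi|^2(x)\big)^{1/2}\le\varkappa(M)^{1/2}\|\phi\|_2.
\]

\begin{lemma}\label{lem:hecke}
Let $\phi,\psi$ be bounded of level $M$, with $\Pi\phi=0$. Let $a=a_p$ or $a=a_p^{-1}a_{p'}$, where $p\ne p'$ are good primes not dividing $M$. Then
\[
\Big|\int\psi\cdot a\phi\Big|\le2\,\Nm p^{-1/4}\|\phi\|_2\|\psi\|_2,\qquad|\Pi(\psi\cdot a\phi)|\le2\,\Nm p^{-1/4}\|\phi\|_*\|\psi\|_*.
\]
\end{lemma}

\begin{proof}
In the integral we may replace $a$ by the product of the averaging Hecke operators of the $r$ factors at $p$ (and $p'$). These are contractions. By Jacquet--Langlands and the bound $1/4$ towards Ramanujan \cite{GJ}, the one attached to $\bG_j$ and $p$ has norm at most $2\Nm p^{-1/4}$ on the orthogonal complement of the $\bG_j(\A)^+$-invariant vectors. This gives the first bound.

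The function $\psi\cdot a\phi$ is invariant under the diagonal matrices in $K_p$ (and $K_{p'}$), whose determinants exhaust the units. So $\Pi(\psi\cdot a\phi)$ is constant on each component $X$ of level $M$. Apply the first bound to $\psi1_X$ and $\phi1_{Xa}$.
\end{proof}

\section{Instances of Theorems \ref{thm1} and \ref{thm2}}\label{sec:examples}

\noindent{\sc Example 1:} \emph{Maximal level over $\Q$.} Here $\varkappa(1)=1$, so $\mu(\Pi f)=\int f$ for $f$ of level $1$. In the setting of \cite[Theorem 1]{BB} each $D_j$ is comparable to $|\operatorname{disc}E|$. Thus that theorem holds with the rate $\exp(-c\log D/\log\log D)$, without GRH and without the restriction to the discrete spectrum. No invariance at infinity is required. For instance, packets of closed geodesics equidistribute at this rate on the product of the unit tangent bundles of the modular surface and a Shimura curve.

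\medskip
\noindent{\sc Example 2:} \emph{Growing level.} If $\bG(F_\infty)$ is compact, the set $[\bG]/K(M)\bG(F_\infty)$ is finite, and functions on it have $\Lip(f)=0$. Theorem \ref{thm1} then gives equidistribution in total variation, uniformly for $M\le D^\delta$.

\medskip
\noindent{\sc Example 3:} \emph{Towers.} Fix $E$ and ${\rm g}_\infty$, and let $\fc=p^n$ for a fixed prime $p$. This is the situation which Vatsal \cite{Vat} and Cornut \cite{Co} treat by Ratner's theorems. Taking for $\fb$ a suitable power of $p$, Theorem \ref{thm2} saves a power of $D$. More generally, a power is saved whenever $\fc$ has a divisor with norm between $D^\varepsilon$ and $D^\delta$.

\section{Reduction to a non-concentration estimate}\label{sec:reduction}

The following is the main technical result of the paper.

\begin{theorem}\label{thm3}
Assume $(\mathrm{H}_A)$ and $\log D_j\le(\log D)^A$ for all $j$. There is $\delta_1>0$ such that every $\Phi$ of level at most $D^{\delta_1}$ with $|\Phi|\le1$ satisfies
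\[
\mu(|\Phi|)\ll\|\Phi\|_*^{\delta_1}+(1+\Lip(\Phi))D^{-\delta_1}.
\]
\end{theorem}

In this section we deduce Theorems \ref{thm1} and \ref{thm2}. We may assume $\|f\|_\infty\le1$.

\subsection{Averaging over the torus}\label{sec:average}

We prove Theorem \ref{thm1} by induction on $r$. Order the factors so that $D_1\le\dots\le D_r$. Let $s$ be the largest index with $\log D_{s+1}>(\log D_s)^2$, and put $s=0$ if there is none. Write
\[
\bG'=\prod_{j\le s}\bG_j,\qquad\bG''=\prod_{j>s}\bG_j,\qquad D''=D_{s+1},
\]
and mark the other objects attached to these groups in the same way. With $A'=\max(A,2^r)$ we have $\log D_r\le(\log D'')^{A'}$. Hence Theorem \ref{thm3} applies to $\mu''$, with $A'$ in place of $A$. We take $\delta\le\delta_1/2$.

Put $R=(\log D'')^{3A'}$ and $k=\lfloor\delta_1\log D''/(2\log2R)\rfloor$. Choose primes $p_1,\dots,p_k$ as in \eqref{supply}, and define
\[
\Phi_0=f-\Pi''f,\qquad\Phi_i=\tfrac12(\Phi_{i-1}+a_{p_i}\Phi_{i-1}),\qquad\Phi=\Phi_k.
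\]
Then $\mu(\Phi)=\mu(\Phi_0)$ and $\Pi''\Phi_i=0$. Moreover $|\Phi|\le2$, $\Lip(\Phi)\le2\Lip(f)$, and $\Phi$ has level at most $D''^{\,\delta_1}$. Expanding the square and applying Lemma \ref{lem:hecke} on $\bG''$ to the cross term, we find
\[
\sup_{x'\in[\bG']}\|\Phi_i(x',\cdot)\|_*^2\le\frac34\sup_{x'\in[\bG']}\|\Phi_{i-1}(x',\cdot)\|_*^2.
\]
Since $k\gg\log D''/\log\log D''$, Theorem \ref{thm3} gives, for every $x'\in[\bG']$,
\begin{equation}\label{fibre}
\mu''(|\Phi(x',\cdot)|)\ll\exp\Big(-c\frac{\log D''}{\log\log D''}\Big)+\Lip(f)D''^{\,-\delta_1}.
\end{equation}
If $s=0$, this proves Theorem \ref{thm1}.

\subsection{Factors of different sizes}

Let $s\ge1$ and $U=U'_\epsilon K'(M)$ with $\epsilon=D_s^{-2}$. Choose a maximal family of points $x_i\in Y'$ such that the sets $x_iU$ are disjoint. By \eqref{density} and Lemma \ref{lem:special} it has at most $D_s^C$ members. Every $x'\in Y'$ has the form $x_iu$ with $u\in UU^{-1}$. For $j\le s$ the element
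\[
b=\tilde x_{i,j}\,(u_j\bv_ju_j^{-1}-\bv_j)\,\tilde x_{i,j}^{-1}
\]
is rational, because $\tilde x_i$ and $\tilde x_iu$ both lie above $Y'$. If it were non-zero, we would have $1\ll\|b\|\ll\h(\tilde x_i)^2\epsilon D_s^{1/2}\ll D_s^{-1}$. So $u_j$ centralizes $\bv_j$, and $u$ commutes with every $a_p$. It follows that $\Phi(x',x'')=\Phi(x_i,x'')+O(\epsilon\Lip(f))$. Therefore
\[
|\mu(f-\Pi''f)|\le\sum_i\mu''(|\Phi(x_i,\cdot)|)+O(\epsilon\Lip(f))\ll(1+\Lip(f))D^{-1},
\]
by \eqref{fibre} and $\log D''>(\log D_s)^2$.

It remains to treat $\Pi''f$, which depends on $x''$ only through the classes of the $\nr x_j$ in $\A^\times/F^\times\A^{\times2}$. On $Y$ we have $\nr x_j=\nr x_1\cdot\nr{\rm g}_j/\nr{\rm g}_1$. Substituting these values in $\Pi''f$ gives a function $f'$ on $[\bG']$ of level $M$, with $|f'|\le1$ and $\Lip(f')\le\Lip(f)$. It satisfies $\mu'(f')=\mu(\Pi''f)$ and $\mu'(\Pi'f')=\mu(\Pi f)$. The induction hypothesis completes the proof of Theorem \ref{thm1}.\qed

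\subsection{Averaging over units}

We now prove Theorem \ref{thm2}. Put $\phi=f-\Pi f$. For $t\in\widehat{\mathcal{O}}_{\fc/\fb}^\times$ let $a(t)={\rm g}^{-1}\iota(t){\rm g}\in H$, and let $\Phi$ be the average of $a(t)\phi$ over this compact group. Then $\mu(\Phi)=\mu(\phi)$.

Let $\fd\mid\fb$ be the smallest divisor with $t\in\widehat{\mathcal{O}}_{\fc/\fd}$. By the hypothesis on the orders, every component of $a(t)$ has elementary divisors in the ratio $\fd^2$. So $\Phi$ has level $M\,\Nm\fb^2$. The index formula
\[
[\widehat{\mathcal{O}}_E^\times:\widehat{\mathcal{O}}_\fc^\times]=\Nm\fc\prod_{p\mid\fc}\Big(1-\frac{\eta_E(p)}{\Nm p}\Big)
\]
shows that a given $\fd$ occurs with probability $\ll\Nm\fd\,\Nm\fb^{-1+\varepsilon}$. The standard decay of matrix coefficients \cite[\S2.5]{MV2}, applied factor by factor as in Lemma \ref{lem:hecke}, gives
$|\langle a(t)\phi,\phi\rangle|\ll M^C\Nm\fd^{-c_0}$
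for an absolute $c_0\in(0,1)$. Summing over $\fd$, we obtain
\[
\|\Phi\|_*^2\le\varkappa(M\,\Nm\fb^2)\|\Phi\|_2^2\ll M^C\Nm\fb^{-c_0/2}.
\]
For small $\delta$ the claim follows from Theorem \ref{thm3}.\qed

\begin{remark}\label{rem:limit}
All the translates in our averages must have a common level of size at most $D^{\delta_1}$. For maximal orders their number is bounded by the divisor function, whose maximal order explains the rate in Theorem \ref{thm1}. A power saving would follow if Theorem \ref{thm3} held for the average of $a_pf$ over all good primes with $\Nm p\le D^\varepsilon$. That function has exponentially large level, and our proof does not apply to it.
\end{remark}

\section{Heuristics}\label{sec:heuristics}

This section is not used in the proofs. At a good prime $q$, the element $a_q$ moves a point $x\in Y$ to one of $(\Nm q+1)^r$ Hecke neighbours. Call this choice the \emph{direction} $\ell_q(x)$. If the directions at several primes were nearly uniform and independent, mixing of Hecke operators would push $\mu$ out of every small set.

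Translate $x$ using other primes. This preserves $\mu$ and replaces $\ell_q$ by $\gamma\ell_q$, where $\gamma\in\bG(F)$ is determined by the directions at those primes. Since $D$ is large and the algebras are distinct, $\gamma$ is not concentrated on any proper subgroup, so it expands modulo $q$. If $\gamma$ were independent of $\ell_q$, the law of $\ell_q$ would be uniform. In general we get a dichotomy: either $\ell_q$ has almost full entropy, or revealing $\gamma$ multiplies its entropy deficiency by a fixed factor $1+\theta$. The deficiency is $O(\log\Nm q)$, so the second alternative cannot occur too often.

We must also handle sets whose $\mu$-measure is a small negative power of $D$. We therefore condition on a whole cube of translates lying in the set. The conditioned measure is no longer $H$-invariant, but the symmetries of the cube take the place of invariance.

\section{Escape from subgroups}\label{sec:escape}

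For the rest of the paper we assume the hypotheses of Theorem \ref{thm3}. Let $m$ be a large fixed integer and $Q=D^{1/m}$. By \eqref{supply} we can fix a set $\cQ$ of at least $Q^{1/2}$ good primes with distinct norms in $[Q,2Q]$. Note that $\log D_j=Q^{o(1)}$. Put
\[
\Omega=\{x\in[\bG]:\alpha(x)\ge\tfrac12Q^{-1/2}\},
\]
so that $\h(\tilde x)\le Q$ for $x\in\Omega$, by \eqref{lift}.

\begin{lemma}\label{lem:cusp}
We have $\mu(\Omega)\ge1-Q^{-1/3}$.
\end{lemma}

\begin{proof}
We may assume that some algebra is split. For $x\in Y$ there is at most one line with $|\xi|_{\tilde x}<1$. Let $\Sigma(x)$ be the set of its special primes, or the empty set if there is no such line. By Lemma \ref{lem:special}, $|\Sigma(x)|\le Q^{o(1)}$. If $x\notin\Omega$ and $q\in\cQ\setminus\Sigma(x)$, then $|\xi|_{\tilde xa_q}=\Nm q^{1/2}|\xi|_{\tilde x}<1$. Since $a_q^{-1}$ shortens this vector, $q\in\Sigma(xa_q)$. Averaging over $q$ and using invariance, we get $1-\mu(\Omega)\le2Q^{o(1)}/|\cQ|$.
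\end{proof}

For $\bq\subset\cQ$ write $a(\bq)=\prod_{q\in\bq}a_q$. By a \emph{proper coset} we mean a set $\bL(F)\gamma$, where $\gamma\in\bG(F)$ and $\bL\ne\bG$ is an algebraic $F$-subgroup. Left cosets give the same family of sets.

\begin{lemma}\label{lem:coset}
Let $y\in Y\cap\Omega$, and let $k$ be a multiple of $5$ with $50\le k\le m$. Define $\gamma(\bq)\in\bG(F)$ by requiring that $x_\bq=\gamma(\bq)\tilde ya(\bq)$ lie in the fundamental domain. For any proper coset, there are $O(|\cQ|^{4k/5})$ sets $\bq$ of size $k$ such that $ya(\bq)\in\Omega$ and $\gamma(\bq)$ lies in that coset.
\end{lemma}

\begin{proof}
Suppose that $\bL\ne\bG$ projects onto every factor. By Goursat's lemma its projection to some $\bG_i\times\bG_j$ is the graph of an $F$-isomorphism, contradicting $\bB_i\not\cong\bB_j$. So some projection of $\bL$ is proper. We work in that factor and drop the index $j$.

A proper algebraic subgroup of $\PGL_2(\bar F)$ has a subgroup of index at most $60$ which fixes a line. The elements of $\bB(F)$ preserving this line form a proper subalgebra $\mathcal{R}$. It therefore suffices to bound the size of a family $\mathcal{T}$ of sets as in the statement such that
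\[
\beta(\bq,\bq'):=\gamma(\bq)\gamma(\bq')^{-1}=x_\bq\,a(\bq)^{-1}a(\bq')\,x_{\bq'}^{-1}\in\mathcal{R}^\times/F^\times\qquad(\bq,\bq'\in\mathcal{T}).
\]
Put $l=k/5$ and suppose that $|\mathcal{T}|>|\cQ|^{k-l}$. Then two members of $\mathcal{T}$ have $k-l$ primes in common. They give a non-scalar $\beta\in\mathcal{R}$ with $\|\beta\|\ll Q^{l+2}$. In particular, either $\mathcal{R}$ is a quadratic field, or $\bB=M_2$ and $\mathcal{R}$ preserves a rational line. Fix $\bq'\in\mathcal{T}$.

\emph{Case 1: $\mathcal{R}=F(\beta)$ is a field.} Put $\beta_0=\beta-\bar\beta$ and $v'=x_{\bq'}\bv x_{\bq'}^{-1}$. Both are rational of trace zero. They are not proportional, since $\|v'\|\gg Q^{m/2-2}$ and $\|\beta_0\|\ll Q^{l+2}$. Hence $b=v'\beta_0-\beta_0v'\ne0$. This element anticommutes with $v'$, and $F(v')$ is a field, so $\nr b\ne0$.

Let $\bq\in\mathcal{T}$ and $q\in\bq\setminus\bq'$. Scale all elements to be primitive at $q$. Modulo $q$, the element $\beta(\bq,\bq')$ has rank one, and its kernel is spanned by the second column of $x_{\bq',q}$. This is an eigenvector of $v'$. It is also an eigenvector of $\beta_0$, because $\beta(\bq,\bq')$ is a non-scalar linear combination of $1$ and $\beta_0$ modulo $q$. Therefore
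\[
|\nr b|_q\le\Nm q^{-1}\|v'\|_q^2\|\beta_0\|_q^2.
\]
By the product formula only $O(\log(\|v'\|\,\|\beta_0\|))=Q^{o(1)}$ primes have this property. Thus $|\mathcal{T}|\le Q^{o(1)}$, a contradiction.

\emph{Case 2: $\xi\mathcal{R}\subset F\xi$.} Let $\xi\beta=\lambda\xi$. Then $\xi$ is orthogonal to the columns of the non-zero matrix $\beta-\lambda$, so $|\xi|_1\ll\|\beta\|\ll Q^{l+2}$. Put $\hat y=\gamma(\bq')\tilde y$. For $\bq\in\mathcal{T}$ we have $x_\bq=\beta(\bq,\bq')\hat ya(\bq)$, and hence
\[
|\xi|_{\hat ya(\bq)}=|\xi|_{x_\bq}\ll Q^{l+3}.
\]
In particular $|\xi|_{\hat y}\le Q^{O(1)}$, so by Lemma \ref{lem:special} there are $Q^{o(1)}$ special primes for $(\xi,\hat y)$. If $\bq$ contains $s$ of them, then
\[
|\xi|_{\hat ya(\bq)}\gg Q^{k/2-s}|\xi|_{\hat y}\gg Q^{k/2-s-1/2},
\]
as $y\in\Omega$. It follows that $k-s\le k/2+l+4$. Thus $|\mathcal{T}|\le Q^{o(1)}|\cQ|^{7k/10+4}$, again a contradiction because $k\ge50$.
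\end{proof}

\section{Expansion}\label{sec:expansion}

Let $\Gamma=\prod_{i=1}^{2r}\SL_2(\mathbb{F}_{p_i})$, where the $p_i\in[Q,2Q]$ are primes, not necessarily distinct. We quote Varj\'u's flattening theorem \cite{Var} (Theorem 3 of the arXiv version), whose hypotheses on the group are verified there for such products, using \cite{He}.

\smallskip
\emph{For every $\varepsilon>0$ there is $\varepsilon'>0$, depending only on $\varepsilon$ and $r$, with the following property. If a probability measure $\tau$ on $\Gamma$ satisfies $\|\tau\|_2>|\Gamma|^{-1/2+\varepsilon}$, and $\tau(g\Lambda)<[\Gamma:\Lambda]^{-\varepsilon}$ for all cosets of proper subgroups $\Lambda$, then $\|\tau*\tau\|_2\ll\|\tau\|_2^{1+\varepsilon'}$.}
\smallskip

\begin{lemma}\label{lem:BG}
For each $c_2>0$ there is $c_3>0$ such that the following holds for large $Q$. If a probability measure $\sigma$ on $\prod_i\PSL_2(\mathbb{F}_{p_i})$ gives mass at most $Q^{-c_2}$ to every coset of a proper subgroup, then $\|\pi(\sigma)\|\le Q^{-c_3}$ for every non-trivial irreducible unitary representation $\pi$.
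\end{lemma}

\begin{proof}
Lift $\sigma$ to $\Gamma$, uniformly on the fibres. Since $\Gamma$ is perfect, proper subgroups have proper images, and the hypothesis persists. It is inherited by all convolution powers of $\tau=\check\sigma*\sigma$. In particular $\|\tau\|_2\le Q^{-c_2/2}$. Choose $\varepsilon$ with $|\Gamma|^\varepsilon<Q^{\min(c_2,1/4)}$. After boundedly many applications of the flattening theorem we reach $\|\tau^{*n}\|_2\le|\Gamma|^{-1/2+\varepsilon}$. By Plancherel,
\[
\dim\pi\cdot\|\pi(\sigma)\|^{4n}\le|\Gamma|\,\|\tau^{*n}\|_2^2\le Q^{1/2},
\]
and $\dim\pi\ge(Q-1)/2$.
\end{proof}

For $n=(q,q')\in\cQ^2$ put $Z_n=\PP^1(\fo/q)^r\times\PP^1(\fo/q')^r$. An element $\gamma\in\bG(F)$ lying in both $K_q$ and $K_{q'}$ permutes $Z_n$ by reduction. To any other $\gamma$ we attach the identity permutation.

\begin{lemma}\label{lem:expansion}
There is $c_1\in(0,1)$, depending only on $\bG$, with the following property. Let $\sigma$ be a probability measure on $\bG(F)$, supported on elements of height $Q^{O(1)}$, which gives mass at most $Q^{-1}$ to every proper coset. Then, for all but a proportion $O(Q^{-1/4})$ of the $n\in\cQ^2$, the operator $\sum_\gamma\sigma(\gamma)\gamma$ has norm at most $Q^{-c_1}$ on the functions of mean zero on $Z_n$.
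\end{lemma}

\begin{proof}
For $b,b'\in\bG$ let $t_j=\tr[b_j^{60},b_j'^{\,60}]$, the commutator being taken in the norm one group of $\bB_j$. Put $t_0=2$ and
\[
P(b,b')=\prod_{0\le i<j\le r}(t_i-t_j).
\]
This is a non-zero regular function on $\bG\times\bG$.

Let $q\ne q'$, and let $\Lambda$ be a proper subgroup of $\Gamma_n=\PSL_2(\fo/q)^r\times\PSL_2(\fo/q')^r$. We claim that $P$ vanishes on $\Lambda\times\Lambda$ modulo $q$ or modulo $q'$. If some projection of $\Lambda$ is proper, then by Dickson's classification it is triangular, contained in a dihedral group, or of exponent dividing $60$. In each case the $60$-th powers have a common eigenvector over the algebraic closure, and $t_j=2$. Otherwise, by Goursat's lemma, two factors are linked by an isomorphism. They belong to the same prime, as $\Nm q\ne\Nm q'$. The isomorphism is a conjugation by an element of $\PGL_2$, so $t_i=t_j$. This proves the claim.

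Choose an $F$-rational representation $\varrho$ of $\bG$ such that $P(b,b')$ is a bilinear form in $\varrho(b)$ and $\varrho(b')$, and put $s=(\dim\varrho)^2$. Let $\gamma_0,\dots,\gamma_s$ be independent with law $\sigma$. Let $\mathcal{A}_i$ be the unital algebra generated by the $\varrho(\gamma_0^{-1}\gamma_l)$ with $l\le i$. Then $\bL_i=\varrho^{-1}(\mathcal{A}_i\otimes\bar F)$ is an algebraic $F$-subgroup. If $\bL_i\ne\bG$, then $\mathcal{A}_{i+1}\ne\mathcal{A}_i$, except with conditional probability at most $Q^{-1}$. So $\bL_s=\bG$ with probability at least $1-s/Q$.

In that case we call the tuple \emph{generic}. The algebra $\mathcal{A}_s$ is spanned by products of at most $s$ generators. Hence a generic tuple admits two products $b,b'$ of at most $s$ of the $\gamma_0^{-1}\gamma_l$ with $P(b,b')\ne0$. This number has height $Q^{O(1)}$. Call $q\in\cQ$ \emph{exceptional} for the tuple if it divides this number or if some $\gamma_l\notin K_q$. There are $O(1)$ exceptional primes.

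Put $c_2=1/(4s+4)$. Call $n=(q,q')$ with $q\ne q'$ \emph{bad} if $\sigma$ gives mass more than $Q^{-c_2}$ either to the elements outside $K_q\cap K_{q'}$, or to the elements reducing into one left coset of a proper subgroup of $\Gamma_n$. (The coset is taken in the corresponding product of groups $\PGL_2$.) For bad $n$, all of $\gamma_0,\dots,\gamma_s$ lie in the offending set with probability at least $Q^{-1/4}$. By the claim, the tuple is then non-generic, or one of $q,q'$ is exceptional. Averaging over $n$, we see that the proportion of bad $n$ is
\[
\ll Q^{1/4}(Q^{-1}+|\cQ|^{-1})\ll Q^{-1/4}.
\]
The pairs with $q=q'$ have proportion at most $Q^{-1/2}$.

For any remaining $n$, split $\sigma$ into its part outside $K_q\cap K_{q'}$ and the $4^r$ parts reducing into the cosets of $\Gamma_n$. Each part has mass at most $Q^{-c_2/2}$, or else, after normalization and translation, satisfies the hypothesis of Lemma \ref{lem:BG} with $c_2/2$. As $\Gamma_n$ is transitive on $Z_n$, the result follows.
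\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{sec:proof}

Let $\mu_1$ be the average of the right translates of $\mu$ by $U_{1/Q}$. It is invariant under every $a_p$. Our primary goal is the following.

\begin{prop}\label{prop}
There are $m\in\mathbb{N}$ and $\eta\in(0,1)$, depending only on $\bG$, such that with $Q=D^{1/m}$ every set $\cB\subset[\bG]$ of level $M<Q$ with $\vol(\cB)\le Q^{-1/40}$ satisfies $\mu_1(\cB)\le Q^{-\eta}$.
\end{prop}

The proof occupies Sections \ref{sec:entropy}--\ref{sec:completion}. We deduce Theorem \ref{thm3} in Section \ref{sec:endgame}.

\subsection{An entropy inequality}\label{sec:entropy}

Write $\KL(\pi\|\nu)=\int\log(d\pi/d\nu)\,d\pi$ for the relative entropy. Let $X$ be a random variable whose range carries a reference probability measure. Its \emph{deficiency} $\Delta(X\mid W)$ is the expected relative entropy of the law of $X$ given $W$ with respect to that measure. Tuples get the product reference measure. We use the following standard facts \cite[Ch.~2]{CT}.
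\begin{itemize}
\item The chain rule holds, and applying a map to both measures does not increase $\KL$.
\item The deficiency increases when $W$ is refined, and $\Delta(X\mid W)-\Delta(X)$ is the mutual information $I(X;W)$.
\item $I(X;W)$ is at most the relative entropy of the law of $(X,W)$ with respect to any product measure.
\end{itemize}
The next lemma is an entropic form of hypercontractivity.

\begin{lemma}\label{lem:gain}
Let $Z$ be a probability space, $\nu$ a probability measure on $Z\times Z$, and $0<\theta,\lambda\le1$. Let $(z,z')$ have law $\pi$ on $Z\times Z$, with marginal densities $\rho,\rho'\le\lambda^{-1/\theta}$. Suppose that $\phi=\rho^{(1+\theta)/2}$ and $\psi=\rho'^{\,(1+\theta)/2}$ satisfy
\begin{equation}\label{mixing}
\int\phi\otimes\psi\,d\nu\le\varkappa\|\phi\|_1\|\psi\|_1+\lambda\|\phi\|_2\|\psi\|_2.
\end{equation}
Then $\KL(\pi\|\nu)\ge\frac{1+\theta}2\big(\Delta(z)+\Delta(z')\big)-\log(\varkappa+1)$.
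\end{lemma}

\begin{proof}
We have $\|\phi\|_1\le1$ and $\|\phi\|_2^2=\int\rho^{1+\theta}\le\lambda^{-1}$, and likewise for $\psi$. So the integral in \eqref{mixing} is at most $\varkappa+1$. By Jensen's inequality,
\[
\int\log(\phi\otimes\psi)\,d\pi\le\KL(\pi\|\nu)+\log\int\phi\otimes\psi\,d\nu.\qedhere
\]
\end{proof}

\subsection{Setting up the cube}

We shall choose $m$ and a constant $\kappa\in(0,1/10)$ in Section \ref{sec:completion}, and put $\eta=2^{-m-1}\kappa$. Suppose that $\cB$ violates the proposition. No prime of $\cQ$ divides $M$.

Let $t\in[\bT]$ be Haar-random. Let $u$ be Haar-random among the elements of $U_{1/Q}K(M)$ which are trivial at the primes of $\cQ$. Let $q_i^0,q_i^1\in\cQ$ be uniform, for $1\le i\le m$. All these variables are independent. For $\omega\in\{0,1,*\}^m$ put
\[
x_\omega=\bG(F)\,\iota(t)\,{\rm g}\,u\prod_{i:\ \omega_i\ne*}a_{q_i^{\omega_i}}.
\]
By invariance, each $x_\omega$ is independent of the primes, and its law does not depend on $\omega$. It lies in $\cB$ with probability $\mu_1(\cB)$. Replacing ${\rm g}$ by ${\rm g}u$ changes each $D_j$ by a bounded factor and changes nothing at the primes of $\cQ$. So Lemmas \ref{lem:cusp} and \ref{lem:coset} apply uniformly in $u$.

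We call the $\omega\in\{0,1\}^m$ \emph{vertices}. Let $\cE$ be the event that the $2m$ primes are distinct, all $3^m$ points $x_\omega$ lie in $\Omega$, and $x_\omega\in\cB$ for every vertex. For fixed $t,u$, apply the Cauchy--Schwarz inequality once in each of the $m$ directions, as for the Gowers box norm, and then apply Jensen's inequality in $t,u$. This shows that all vertices lie in $\cB$ with probability at least $\mu_1(\cB)^{2^m}\ge Q^{-\kappa/2}$. By Lemma \ref{lem:cusp},
\begin{equation}\label{event}
\PP(\cE)\ge Q^{-\kappa/2}-O(Q^{-1/3})\ge Q^{-\kappa}.
\end{equation}
Let $\PP'=\PP(\,\cdot\mid\cE)$. \emph{All deficiencies and informations below are computed under $\PP'$.} This measure is invariant under permutations of the indices $i$ and under each exchange $q_i^0\leftrightarrow q_i^1$. We refer to this as symmetry.

For vertices $\omega,\omega'$ define $\gamma(\omega,\omega')\in\bG(F)$ by
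\[
\tilde x_{\omega'}=\gamma(\omega,\omega')\,\tilde x_\omega\prod_ia_{q_i^{\omega_i}}^{-1}a_{q_i^{\omega_i'}}.
\]
These elements form a cocycle. On $\cE$, if $\omega$ and $\omega'$ differ in $k$ places, then $\gamma(\omega,\omega')$ has height $\ll Q^{k+2}$.

Identify the neighbours of the base point in the tree of $\PGL_2(F_q)$ equivariantly with $\PP^1(\fo/q)$. The \emph{edge} at $\omega$ in direction $i$ is $e_i(\omega)=(n,\ell)$, where
\[
n=(q,q')=(q_i^{\omega_i},q_i^{1-\omega_i}),\qquad\ell=\big(\tilde x_{\omega,q}a_q^{-1}K_q,\ \tilde x_{\omega,q'}a_{q'}K_{q'}\big)\in Z_n.
\]
Under the reference measure for an edge, $n$ is uniform in $\cQ^2$ and $\ell$ is uniform in $Z_n$. On $\cE$ we have two basic relations.
\begin{enumerate}
\item[(a)] If $\omega'_i=\omega_i$, then $\gamma=\gamma(\omega,\omega')$ lies in $K_q\cap K_{q'}$, and $e_i(\omega')=(n,\gamma\ell)$.
\item[(b)] If $\omega'$ differs from $\omega$ only at $i$, then $\ell=(\gamma^{-1}K_q,\gamma^{-1}K_{q'})$ with $\gamma=\gamma(\omega,\omega')$.
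\end{enumerate}

Let $W_k(\omega)$ record the pairs $(q_i^{\omega_i},q_i^{1-\omega_i})$ for $i\le k$, together with the $\gamma(\omega,\omega')$ for the $2^k$ vertices $\omega'$ which agree with $\omega$ outside $\{1,\dots,k\}$. On $\cE$ it takes at most $Q^{C_k}$ values, where $C_k$ depends only on $k$ and $\bG$. By (b) it determines $e_1(\omega),\dots,e_k(\omega)$. Write $e_i=e_i(\mathbf{0})$ and
\[
d_k=\Delta(e_m\mid W_k(\mathbf{0}))\qquad(0\le k<m).
\]
The sequence $d_k$ is non-decreasing, and $0\le d_k\le(2r+3)\log Q$.

\subsection{Growth of the deficiency}

Put $\theta=c_1/(3r)$, with $c_1$ as in Lemma \ref{lem:expansion}.

\begin{lemma}\label{lem:growth}
For every $k$ there is $k'>k$, depending only on $k$ and $\bG$, such that if $m>k'$ then
\[
d_{k'}\ge(1+\theta)d_k-3\kappa\log Q.
\]
\end{lemma}

\begin{proof}
Choose $k'$ so that $k'-k$ is a multiple of $5$ and at least $20C_k+50$. Let $\omega$ be the vertex with $\omega_i=1$ exactly for $k<i\le k'$. Put
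\[
W=(W_k(\mathbf{0}),W_k(\omega)),\qquad\gamma=\gamma(\mathbf{0},\omega),\qquad e_m=(n,\ell).
\]
Both $W$ and $\gamma$ are determined by $W_{k'}(\mathbf{0})$. Let $\sigma_W$ be the law of $\gamma$ given $W$, under $\PP'$.

We first show that $\sigma_W$ usually expands on $Z_n$. Fix all variables except the $q_i^1$ with $k<i\le k'$, and call the set of these primes $\bq$. Let $y$ be the point whose index has $*$ in these positions and $0$ elsewhere. In the notation of Lemma \ref{lem:coset} we have $\gamma=\gamma(\bq)\gamma_0^{-1}$, where $\gamma_0$ does not depend on $\bq$. Hence, for every proper coset,
\[
\PP(\cE\text{ holds and $\gamma$ lies in the coset})\ll|\cQ|^{-(k'-k)/5}\le Q^{-2C_k-5}.
\]
Call a value $w$ of $W$ \emph{typical} if $\PP(\cE,\,W=w)\ge Q^{-2C_k-1}$. Atypical values have total $\PP'$-probability at most $Q^{\kappa-1}$. For typical $w$, the measure $\sigma_w$ satisfies the hypotheses of Lemma \ref{lem:expansion}.

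The variable $W$ is a function of $x_{\mathbf{0}}$ and the primes with $i\le k'$. So under $\PP$ the pair $n$ is uniform and independent of $W$. By \eqref{event} this has two consequences. First,
\begin{equation}\label{primes}
\Delta(n\mid W)\le\kappa\log Q.
\end{equation}
Second, outside a set of pairs $(W,n)$ of $\PP'$-probability $O(Q^{\kappa-1/4})$, the measure $\sigma_W$ has norm at most $Q^{-c_1}$ on the functions of mean zero on $Z_n$.

Let $\pi_{W,n}$ be the law of $(\ell,\gamma\ell)$ given $(W,n)$. Let $\nu_{W,n}$ be the law this pair would have if $\gamma$ and $\ell$ were independent, with $\gamma$ of law $\sigma_W$ and $\ell$ uniform. Apply the chain rule in the order $W$, $n$, $(\gamma,\ell)$, and then push forward. This gives
\[
d_{k'}\ge\Delta(e_m\mid W,\gamma)\ge\Delta(n\mid W)+\mathbb{E}'\,\KL(\pi_{W,n}\|\nu_{W,n}).
\]
For non-exceptional $(W,n)$, the inequality \eqref{mixing} holds with $\varkappa=1$ and $\lambda=Q^{-c_1}$. All densities on $Z_n$ are at most $|Z_n|\le Q^{3r}=\lambda^{-1/\theta}$, so Lemma \ref{lem:gain} applies. The exceptional pairs contribute $o(\log Q)$ to any deficiency on $Z_n$. Therefore
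\[
d_{k'}\ge\frac{1+\theta}2\big(\Delta(\ell\mid W,n)+\Delta(\gamma\ell\mid W,n)\big)-o(\log Q).
\]
By \eqref{primes},
\[
\Delta(\ell\mid W,n)=\Delta(e_m\mid W)-\Delta(n\mid W)\ge d_k-\kappa\log Q.
\]
The same bound holds for $\gamma\ell$. Indeed $(n,\gamma\ell)=e_m(\omega)$ by (a), and $\Delta(e_m(\omega)\mid W_k(\omega))=d_k$ by symmetry. The lemma follows.
\end{proof}

\subsection{Completion of the proof of Proposition \ref{prop}}\label{sec:completion}

We now show that the smallness of $\cB$ forces $d_k$ to be large.

\begin{lemma}\label{lem:lower}
There are $c_4>0$ and $k_0\in\mathbb{N}$, depending only on $\bG$, such that if $m>k_0$ then $d_{k_0}\ge c_4\log Q$.
\end{lemma}

\begin{proof}
Put $K_\cQ=\prod_{q\in\cQ}K_q$ and $Z=[\bG]/K_\cQ$, with reference measure $\vol$. Our fundamental domain identifies $[\bG]$ with $Z\times K_\cQ$ as a measure space. Let $z,z'\in Z$ be the images of $x_{\mathbf{0}}$ and $x_{(1,0,\dots,0)}$. By symmetry they have the same law. This law has level $M$, because $\cB$ and $\Omega$ do. It is supported on $\cB$, so
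\begin{equation}\label{small}
\Delta(z)\ge\tfrac1{40}\log Q.
\end{equation}

Let $V$ consist of $t$ and all the primes. We have $x_{\mathbf{0}}=yu$, where $y\in Y$ is a function of $V$. By \eqref{density} and \eqref{event}, the $\PP'$-law of $(z,V)$ has density at most $Q^C$ with respect to the product of $\vol$ and the $\PP$-law of $V$. Hence the density of $z$ is at most $Q^C$, and $I(z;V)\le C\log Q$.

Write $\tilde x_{\mathbf{0}}=\gamma_u\tilde yu$ with $\gamma_u\in\bG(F)$. On $\cE$ this element has height $\ll Q$, so it takes at most $Q^C$ values. Since $u$ is trivial at $\cQ$, the edges $e_i$ are functions of $(V,\gamma_u)$. It follows that $I(z;e_1,\dots,e_k)\le C\log Q$, with $C$ independent of $k$ and $m$. By symmetry and the chain rule, for $k<m$,
\begin{equation}\label{upper}
k\,\Delta(e_1\mid z)\le\Delta(e_1,\dots,e_k\mid z)\le\Delta(e_1,\dots,e_k)+C\log Q\le kd_k+C\log Q.
\end{equation}

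The pair $(z,e_1)$ determines $(z,z')$. Under this map the reference measure goes to the law $\nu$ of $(x,xa_q^{-1}a_{q'})$ in $Z\times Z$, where $x\in[\bG]$ is Haar-random and $q,q'\in\cQ$ are uniform. By Lemma \ref{lem:hecke}, non-negative bounded functions of level $M$ satisfy \eqref{mixing} for $\nu$, with $\varkappa=\varkappa(M)=Q^{o(1)}$ and $\lambda=Q^{-1/5}$. (The terms $q=q'$ contribute at most $|\cQ|^{-1}$ to $\lambda$.) As the density of $z$ is at most $Q^C$, Lemma \ref{lem:gain} applies with an exponent $\theta'>0$ depending only on $\bG$. It gives
\[
\Delta(z)+\Delta(e_1\mid z)=\Delta(z,e_1)\ge(1+\theta')\Delta(z)-o(\log Q).
\]
Combining this with \eqref{small} and \eqref{upper}, we get $d_k\ge(\theta'/40-C/k-o(1))\log Q$. Take $c_4=\theta'/80$ and $k=k_0$ large.
\end{proof}

We can now fix the parameters. Put $\kappa=\min(\theta c_4/6,1/20)$, and choose $s$ with
\[
(1+\theta/2)^sc_4>2r+3.
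\]
Starting from $k_0$, define $k_{i+1}=k_i'$ by Lemma \ref{lem:growth}, and put $m=k_s+1$. By Lemma \ref{lem:lower} we have $3\kappa\log Q\le\theta d_{k_i}/2$ for every $i$. Lemma \ref{lem:growth} then gives $d_{k_{i+1}}\ge(1+\theta/2)d_{k_i}$, so that $d_{k_s}>(2r+3)\log Q$. This contradiction proves Proposition \ref{prop}.\qed

\subsection{The endgame}\label{sec:endgame}

Proposition \ref{prop} concerns polynomially small sets. We reach the others by repeated squaring. Put $\dens(\cB)=\sup\Pi1_\cB\ge\vol(\cB)$. We claim that every set $\cB$ of level at most $Q^{1/2}$ satisfies
\begin{equation}\label{sets}
\mu_1(\cB)\ll\dens(\cB)^\eta+Q^{-\eta}.
\end{equation}
Let $s=2\dens(\cB)$. The claim is trivial if $s>1/2$, and it follows from the proposition if $s\le Q^{-1/40}$. In the remaining range, suppose that $\mu_1(\cB)\ge2s^\eta$. Put $s_i=s^{2^i}$ and let $N$ be the first index with $s_N\le Q^{-1/40}$. Then $s_N>Q^{-1/20}$ and $N\ll\log\log D$. Starting from $\cB_0=\cB$, we construct sets $\cB_i$ for $i\le N$ with
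\[
\dens(\cB_i)\le s_i/2,\qquad\mu_1(\cB_i)\ge2s_i^\eta.
\]

Given $\cB_i$, put $R_i=(4/s_i)^4(\log D)^{3A}$. Take a set of primes as in \eqref{supply}, for $R_i$ and the level of $\cB_i$, and write $\beta=\mu_1(\cB_i)$. By invariance and the Cauchy--Schwarz inequality, the sets
\[
\{x:xa_p\in\cB_i,\ xa_{p'}\in\cB_i\}
\]
have $\mu_1$-measure at least $\beta^2$ on average over $p,p'$. The terms $p=p'$ contribute at most $\beta R_i^{-1/2}\le\beta^2/2$. So for some $p\ne p'$ the measure is at least $\beta^2/2\ge2s_{i+1}^\eta$. Let $\cB_{i+1}$ be this set. By Lemma \ref{lem:hecke},
\[
\dens(\cB_{i+1})\le(s_i/2)^2+2R_i^{-1/4}\,s_i/2\le s_{i+1}/2.
\]
Each step multiplies the level by at most $(2R_i)^2$. Hence all the levels are at most
\[
Q^{1/2}s_N^{-8}\exp\big(O((\log\log D)^2)\big)<Q.
\]
But $\vol(\cB_N)\le Q^{-1/40}$ and $\mu_1(\cB_N)\ge Q^{-\eta/20}$, contrary to Proposition \ref{prop}. This proves \eqref{sets}.

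Finally let $\Phi$ have level at most $Q^{1/2}$, with $|\Phi|\le1$. By Chebyshev's inequality, the set $\cB=\{|\Phi|>\|\Phi\|_*^{1/2}\}$ has $\dens(\cB)\le\|\Phi\|_*$. Therefore
\[
\mu(|\Phi|)\le\mu_1(|\Phi|)+\frac{\Lip(\Phi)}Q\ll\|\Phi\|_*^{1/2}+\|\Phi\|_*^\eta+Q^{-\eta}+\frac{\Lip(\Phi)}Q.
\]
Since $Q=D^{1/m}$, Theorem \ref{thm3} follows with $\delta_1=\eta/(2m)$.\qed

\end{document}
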